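\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{exa}[subsection]{Example}
\newtheorem{rem}[subsection]{Remark}

\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Nklt}{Nklt}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Div}{div}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\J}{\mathcal J}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathbf M}
\newcommand{\NN}{\mathbf N}
\newcommand{\HH}{\mathsf H}
\newcommand{\bir}{\dashrightarrow}
\newcommand{\rddown}[1]{\lfloor #1\rfloor}
\newcommand{\rdup}[1]{\lceil #1\rceil}

\title{On cohomology of non-klt loci of anti-nef pairs}
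\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(X,B)$ be a pair and $X\to Z$ a contraction with $-(K_X+B)$ nef over $Z$. The non-klt locus is known to meet each fibre in at most two connected components. We show that this is the degree one case of a theorem valid in all degrees. We give the optimal bound for the zeroth Hodge graded piece of the cohomology of any fibre relative to the non-klt locus, and a structure theorem when this piece is not zero. The main step extends Koll\'ar's torsion-freeness theorem to the multiplier ideals of such pairs, when they are lc over the generic point of $Z$.
\end{abstract}

\maketitle

\section{\bf Introduction}

The ground field is $\C$ throughout.

Let $(X,B)$ be a projective log smooth pair with coefficients at most $1$. Its non-klt locus is $D=\rddown{B}$, and the groups $H^q(X,\OO_X(-D))$ measure the difference between the cohomology of $\OO_X$ and that of $\OO_D$. When $-(K_X+B)$ is ample they vanish for all $q>0$. The case $q=1$ gives the connectedness principle of Shokurov and Koll\'ar \cite{Sh}\cite[Theorem 17.4]{Ko92}. When $-(K_X+B)$ is only nef the vanishing fails, already for $\PP^1$ with two points.

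In degree one the failure is well understood. Hacon and Han \cite{HH} conjectured that if $-(K_X+B)$ is nef over a base $Z$, then the non-klt locus has at most two connected components along each fibre. Birkar \cite[Theorem 1.2]{Bir} and Filipazzi and Svaldi \cite{FS} proved this. They also showed that two components occur only if the pair is lc and is birationally a family of copies of $(\PP^1,p_1+p_2)$. There are now versions for threefolds in characteristic $p>5$ \cite{FW} and for compact K\"ahler varieties \cite{Das}.

Less is known in higher degrees. For projective Calabi--Yau pairs, the weight zero part of the cohomology, which is that of the dual complex, was treated by Koll\'ar and Xu \cite{KX}, and in \cite{FS} for generalised pairs. Burke \cite{Bu} treats the fibres of rationally connected fibrations between varieties of klt type. In this paper we extend both the bound and the structure theorem of \cite{Bir}\cite{FS} to every degree, for all fibres and arbitrary singularities.

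Fibres and non-klt loci can be very singular, so we use the Hodge theoretic substitute for the cohomology of the structure sheaf. For a reduced projective scheme $A$ and a closed subset $A'$, put
$$
\HH^q(A,A')=\Gr_F^0H^q(A,A';\C),\qquad \HH^q(A)=\HH^q(A,\emptyset),
$$
where $F$ is Deligne's Hodge filtration. The dimension of $\HH^0(A)$ is the number of connected components of $A$. If $A$ and $A'$ are Du Bois, then $\HH^q(A,A')=H^q(A,\mathcal I_{A'})$. In particular, $\HH^q(X,D)=H^q(X,\OO_X(-D))$ in the example above.

\bigskip

{\textbf{Non-klt loci in all degrees.}}
Let $(X,B)$ be a pair, where $B\ge 0$ has arbitrary real coefficients, and let $f\colon X\to Z$ be a contraction with $-(K_X+B)$ nef over $Z$. Fix a $\Q$-factorial dlt model $(X_0,\Delta)$ of the pair (see \ref{ss-gpairs}) and a closed point $z\in Z$. We use the following notation:
\begin{itemize}
\item $X_z$ is the reduced fibre over $z$, and $N_z=X_z\cap\Nklt(X,B)$;
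\item $n=\dim X-\dim Z$;
\item $\nu$ is the numerical dimension of $-(K_X+B)$ on a general fibre of $f$;
\item $r$ is the largest number of components of $\rddown{\Delta}$ through a point over $z$.
\end{itemize}
Thus $r\ge 1$ exactly when $N_z\ne\emptyset$. We set $\binom ab=0$ unless $0\le b\le a$.

\begin{thm}\label{t-main}
Under the above assumptions we have:
\begin{enumerate}
\item for every $q$,
$$
\dim \HH^q(X_z,N_z)\le\binom{n-r-\nu}{q-r};
$$
\item if $\HH^q(X_z,N_z)\neq 0$, then after shrinking $Z$ around $z$ the pair $(X,B)$ is lc, and there are a log resolution $\phi\colon W\to X$ and a contraction $W\to V/Z$ such that every non-klt place is horizontal over $V$. A general fibre $F$ of $W\to V$ is rationally connected, and
$$
r\le\dim F\le q,\qquad K_F+B_F\sim 0,\qquad \kappa(K_F+B_F^{>0})=0,
$$
where $K_W+B_W=\phi^*(K_X+B)$ and $B_F=B_W|_F$.
\end{enumerate}
\end{thm}

In particular, $\dim\HH^q(X_z,N_z)\le\binom{n-1}{q-1}$ whenever $N_z\neq\emptyset$. For $q=1$ this is the Hacon--Han conjecture, and (2) then gives $(F,B_F)\simeq(\PP^1,p_1+p_2)$. So the case $q=1$ contains \cite[Theorem 1.2]{Bir}, see Remark \ref{r-degree-one}. That theorem is not used in the proof. Note that $X_z$ may have dimension larger than $n$.

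The bound is attained for all $n,r,\nu$ with $r+\nu\le n$, and for all $q$ at once. Let $Z$ be a point and
$$
X=(\PP^1)^r\times A\times\PP^{\nu},
$$
where $A$ is an abelian variety of dimension $n-r-\nu$. Let $B$ be the pullback of the toric boundary of $(\PP^1)^r$. Then $H^q(X,\OO_X(-B))\simeq H^{q-r}(A,\OO_A)$. There is no bound for the whole of $H^q(X_z,N_z;\C)$, as one sees by blowing up many points on a smooth plane cubic.

The next statement extends \cite[Theorem 1.3]{Bir} to all degrees. As there, $\tau_E(L/Z)$ is the supremum of the $t\ge 0$ such that $\phi^*L-tE$ is pseudo-effective over $Z$, for a resolution $\phi$ on which $E$ is a divisor.

\begin{cor}\label{c-lefschetz}
In the setting of Theorem \ref{t-main}, the restriction map $\HH^q(X_z)\to\HH^q(N_z)$ is bijective for $q<r-1$. For $q=r-1$ it is injective, with cokernel of dimension at most one. It is bijective for all $q$ in each of the following cases:
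\begin{enumerate}
\item $(X,B)$ is not lc over $z$;
\item some non-klt centre meets $X_z$ and does not dominate $Z$;
\item $\tau_E(-(K_X+B)/Z)>0$ for some non-klt place $E$ whose centre meets $X_z$.
\end{enumerate}
\end{cor}

\bigskip

{\textbf{Direct images of multiplier ideals.}}
When $K_X+B\sim_{\Q,Z}0$, connectedness is proved using Koll\'ar's torsion-freeness theorem \cite[Proposition 4.37]{Ko13}. That theorem is false for general nef twists, and \cite{Bir}\cite{FS} avoid it. We show that it does hold for the multiplier ideal $\J(X,B)$. A \emph{stratum} of the dlt model is $X_0$ itself or an irreducible component of an intersection of components of $\rddown{\Delta}$.

\begin{thm}\label{t-sheaf}
Let $(X,B)$ be a pair and $f\colon X\to Z$ a contraction with $-(K_X+B)$ nef over $Z$. Suppose that $(X,B)$ is lc over the generic point of $Z$. Let $S$ be minimal among the strata of a dlt model which dominate $Z$, and let $r$ be its codimension. Let $(S,B_S)$ be given by adjunction, and let $f_S\colon S\to Z$ be the induced map. Then:
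\begin{enumerate}
\item $Rf_*\J(X,B)$ is a direct summand of $Rf_{S*}\J(S,B_S)[-r]$;
\item $R^qf_*\J(X,B)$ is torsion-free of rank at most $\binom{n-r-\nu}{q-r}$, for every $q$;
\item if this rank is attained for some $r<q<n-\nu$, then each component of a general fibre of $f_S$ has a rational map with rationally connected general fibres onto a finite quotient of an abelian variety of dimension $n-r-\nu$;
\item if all non-klt centres dominate $Z$, then each $R^qf_*\J(X,B)$ is zero or maximal Cohen--Macaulay, hence locally free where $Z$ is smooth.
\end{enumerate}
\end{thm}

Both assertions of (2) are false without the lc assumption, see Example \ref{e-non-lc}. In degree one there is nevertheless a scheme-theoretic connectedness theorem for arbitrary singularities.

\begin{cor}\label{c-scheme}
Let $(X,B)$ be a pair and $f\colon X\to Z$ a contraction with $-(K_X+B)$ nef over $Z$. Then
$$
\OO_Z\to f_*(\OO_X/\J(X,B))
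$$
is surjective, unless some log resolution of $(X,B)$ has a contraction over $Z$ whose general fibre $(F,B_F)$ is $(\PP^1,p_1+p_2)$ or $(\PP^1,2p)$.
\end{cor}

The idea of the proof is as follows. The complex $Rf_*\J(X,B)$ depends only on the nef b-divisor defined by $-(K_X+B)$, taken up to principal divisors. If the complex is not zero, then this b-divisor descends along a tower of Mori fibre spaces, and the complex descends with it, up to a shift. The stratum $S$ dominates the bottom of the tower, which reduces the problem to the klt case. A second tower then reduces the klt case to Koll\'ar's theorem. Finally we pass from sheaves to fibres by Hodge theory and by an MMP argument adapted from \cite[Lemma 3.4]{Bir}. We do not treat the K\"ahler case or positive characteristic.

\bigskip

{\bf Plan of the paper.}
Section 2 collects the tools. Section 3 contains the proofs of Theorem \ref{t-sheaf} and Corollary \ref{c-scheme}, and Section 4 those of Theorem \ref{t-main} and Corollary \ref{c-lefschetz}. As in \cite{Bir}\cite{FS}, the arguments need generalised pairs, and both theorems are proved for them.


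\section{\bf Preliminaries}

Varieties are quasi-projective and divisors have real coefficients. We write $D\sim D'$ if $D-D'$ is the divisor of a rational function. The coefficient of a prime divisor $E$ in $D$ is $\mu_ED$.

\subsection{Models and b-divisors}
Fix the base $Z$. A \emph{model} is a normal variety with a projective surjective morphism to $Z$, and maps between models are over $Z$. A \emph{contraction} is a projective morphism $g\colon Y\to T$ with $g_*\OO_Y=\OO_T$. The canonical divisors on birational models are those of one rational top form.

A \emph{valuation} means $v=c\ord_E$, with $c\in\Q^{>0}$ and $E$ a prime divisor over the variety. If $Y\bir T$ is dominant, then the restriction $v|_T$ to $\C(T)$ is either a valuation or trivial. In the latter case $v$ is \emph{horizontal} over $T$.

A \emph{nef b-divisor} $\M$ on a model $Y$ is given by an $\R$-Cartier divisor $M_W$, nef over $Z$, on some birational model $W$. We say that $\M$ \emph{descends} to $W$, and put $v(\M)=v(M_W)$. The trace $M_Y$ is pseudo-effective over $Z$. If it is $\R$-Cartier, then $v(\M)\le v(M_Y)$ by the negativity lemma. Nef b-divisors pull back along dominant rational maps.

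\begin{lem}\label{l-nef}
Let $\M$ be a nef b-divisor on a model $Y$.
\begin{enumerate}
\item Suppose that $Y$ is $\Q$-factorial, $G\ge0$, and $-(G+M_Y)$ is pseudo-effective over $Z$. Then over the generic point of $Z$ we have $G=0$ and $M_Y\equiv 0$, and $\M$ descends to $Y$.
\item If $g\colon Y\to T$ is a contraction and $M_Y$ is vertical over $T$, then $\M=g^*\M'$ for a nef b-divisor $\M'$ on $T$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\M$ descend to $\pi\colon W\to Y$.

(1) Work on the generic fibre. Both $G$ and $M_Y$ are pseudo-effective, so $G=0$ and $M_Y\equiv0$. Then $M_W-\pi^*M_Y$ is nef and anti-effective, hence zero.

(2) On the generic fibre over $T$, the divisor $M_W$ is nef and anti-effective, so $M_W$ is vertical. After flattening we have an equidimensional contraction $h\colon W\to V$, with $W$ normal and $V$ a resolution of $T$. Let $M'$ be the smallest divisor on $V$ such that $D:=h^*M'-M_W\ge0$. As $-D$ is nef over $V$, its support contains every fibre that it meets. Each component of $D$ maps onto a divisor, so minimality of $M'$ gives $D=0$. In particular $M'$ is nef over $Z$.
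\end{proof}

\subsection{Generalised pairs}\label{ss-gpairs}
We follow \cite[\S4]{BZ} and \cite[2.8]{Bir}, but drop the word ``generalised'' from lc, klt and dlt.

(1) A generalised pair $(X,B+M)$ consists of a model $X$, a divisor $B\ge0$ and a nef b-divisor $\M$ with trace $M$, such that $K_X+B+M$ is $\R$-Cartier. Without the condition $B\ge 0$ we speak of a sub-pair. On a log resolution $\phi\colon W\to X$ to which $\M$ descends, write
$$
K_W+B_W+M_W=\phi^*(K_X+B+M).
$$
The log discrepancy of $v=c\ord_E$, for $E\subset W$, is $a(v,X,B+M)=c(1-\mu_EB_W)$. The \emph{multiplier ideal} is
$$
\J_X=\J(X,B+M)=\phi_*\OO_W(-\rddown{B_W}).
$$
Its sections on an open set $U$ are the regular functions $\varphi$ with $v(\varphi)+a(v,X,B+M)>0$ for all $v$ whose centre meets $U$. Its zero set is the non-klt locus. A klt generalised pair has rational singularities and a small $\Q$-factorialisation.

(2) We call a generalised pair \emph{Calabi--Yau} if $K_X+B+M=0$ as divisors. Then any birational model $Y$ with $B_Y:=-(K_Y+M_Y)\ge 0$ carries a Calabi--Yau generalised pair with the same log discrepancies. Changing the top form adds a principal divisor to $\M$ and does not affect $B$. We write $\nu(\M)$ for the numerical dimension of $M_W$ on a general fibre over $Z$.

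If $-(K_X+B+M)$ is nef over $Z$, then adding its pullback to the nef part gives a Calabi--Yau generalised pair with the same divisors $B_W$. For a usual pair, $\nu(\M)$ is then the number $\nu$ of the introduction. So it is enough to study Calabi--Yau generalised pairs.

(3) Every generalised pair has a \emph{dlt model} \cite[Lemma 2.9]{Bir}. This is a birational contraction $X_0\to X$ with $B_{X_0}=\Delta+G$, where $(X_0,\Delta+M)$ is $\Q$-factorial dlt and $G\ge0$ is supported in $\rddown{\Delta}$. The non-klt locus of $(X_0,B_{X_0}+M)$ is $\rddown{\Delta}$, and its non-lc locus is $\Supp G$.

Each stratum $S$ is normal. Repeated divisorial adjunction \cite[Definition 4.7]{BZ}\cite[\S2]{FS} gives a dlt generalised pair $(S,\Delta_S+M_S)$ whose non-klt centres are the strata properly contained in $S$. If $S\not\subset\Supp G$, we put $B_S=\Delta_S+G|_S$.

(4) On a $\Q$-factorial dlt generalised pair one can run an MMP over $Z$ with scaling of an ample divisor. Either it terminates or the scaling numbers tend to zero. It ends with a Mori fibre space if $K_X+B+M$ is not pseudo-effective over $Z$. See \cite{BCHM}, \cite[Lemma 4.4]{BZ} and \cite[2.5]{Bir}.

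\subsection{Adjunction for fibrations}
Let $g\colon Y\to T$ be a contraction of models. Let $(Y,B+M)$ be a generalised sub-pair with $K_Y+B+M=0$ which is sub-lc over the generic point of $T$. For a valuation $w$ of $T$ put
$$
a_T(w)=\min\{a(v,Y,B+M)\mid v|_T=w\}.
$$
This is an lc threshold, so the minimum exists. The \emph{discriminant} b-divisor $\mathbf C$ has coefficient $1-a_T(\ord_P)$ along each prime divisor $P$ over $T$. The \emph{moduli} b-divisor $\NN$ is defined by $K_V+C_V+N_V=0$ on all birational models $V$ of $T$.

\begin{thm}\label{t-cbf}
The moduli b-divisor is a nef b-divisor in each of the following cases:
\begin{enumerate}
\item $B\ge 0$;
\item $\M=0$, the sub-pair $(Y,B)$ is log smooth, and $h^0(F,\rdup{-B^{<1}|_F})=1$ for a general fibre $F$ of $g$.
\end{enumerate}
\end{thm}

Case (1) is proved in \cite{Fil}\cite{FS} for rational coefficients and in \cite[\S11]{CHLX} for real coefficients. If our original pair has rational coefficients, then only the former is needed. Case (2) is \cite[Theorem 3.6]{FG}, which builds on work of Kawamata and Ambro.

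In case (1), if a component of $g^*P$ dominating the prime divisor $P\subset T$ has multiplicity $m$, then $\mu_PC_T\ge1-1/m$. So $(T,C_T+N)$ is a Calabi--Yau generalised pair, with log discrepancies $a_T$.

\subsection{Vanishing and torsion-freeness}\label{ss-vanishing}
Let $p\colon W\to Z$ be a smooth model.

(1) Let $M$ be a divisor with simple normal crossing support. If $M$ is nef and big over $Z$, then $R^qp_*\OO_W(K_W+\rdup{M})=0$ for $q>0$. If $Z$ is a point and $M$ is nef of numerical dimension $\nu$, then the same holds for $q>\dim W-\nu$. These are forms of Kawamata--Viehweg vanishing.

(2) Let $(W,\Gamma)$ be log smooth and klt, and let $L\sim_\R K_W+\Gamma$ be Cartier. Then the sheaves $R^qp_*\OO_W(L)$ are torsion-free, and
$$
Rp_*\OO_W(L)\simeq\bigoplus_q R^qp_*\OO_W(L)[-q].
$$
These are Koll\'ar's theorems \cite[I, Theorem 2.1; II, Theorem 3.1]{Ko86}. One reduces to $L=K_W$ by making $\Gamma$ rational and taking a cyclic cover.

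\subsection{Hodge theory}
We use Saito's mixed Hodge modules \cite{Sa} and the exactness of $\Gr_F^0$. Part (1) of the next lemma is a standard argument from the theory of Du Bois singularities; compare \cite[Chapter 6]{Ko13} and \cite[Theorem 3.1]{ABW}.

\begin{lem}\label{l-compare}
Let $f\colon X\to Z$ be a contraction of normal varieties, $\mathcal I\subset\OO_X$ an ideal with zero set $N$, and $z\in Z$ a closed point. Put $\mathcal F=R^qf_*\mathcal I$. Then:
\begin{enumerate}
\item $\dim\HH^q(X_z,N_z)\le\dim\mathcal F\otimes\C(z)$;
\item if $\mathcal F$ is torsion-free, then $\dim\HH^q(X_z,N_z)\le\rank\mathcal F$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $j$ be the inclusion of $X\setminus N$ in $X$. There are natural maps
$$
j_!\C\to\mathcal I^{\rm an}\to(\underline\Omega^0_{X_z,N_z})^{\rm an}.
$$
The last term is the Du Bois complex of the pair, whose hypercohomology is $\HH^*(X_z,N_z)$ \cite[\S4]{Kov}. By proper base change we get maps
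$$
H^q(X_z,N_z;\C)=(R^qf_*j_!\C)_z\to\mathcal F^{\rm an}_z\to\HH^q(X_z,N_z)
$$
whose composite is the projection to $\Gr^0_F$. So the second map is surjective, and it factors through $\mathcal F\otimes\C(z)$.

(2) We can assume $\dim Z>0$. Choose a dense open set $Z^\circ$ on which $R^qf_*j_!\C$ is a local system and $\mathcal F$ is locally free. Choose a map from a smooth pointed curve $(C,c)\to(Z,z)$ which sends $C\setminus\{c\}$ into $Z^\circ$. The specialisation map
$$
\sigma\colon H^q(X_z,N_z;\C)\to H^q_{\lim}
$$
to the nearby cohomology along $C$ is a morphism of mixed Hodge structures. For $t\in Z^\circ$ the image of a general point of $C$, (1) gives
$$
\dim\Gr^0_FH^q_{\lim}=\dim\HH^q(X_t,N_t)\le\rank\mathcal F.
$$
So it is enough to show that $\Gr_F^0\ker\sigma=0$.

An element $\alpha\in\ker\sigma$ extends to a section of $R^qf_*j_!\C$ on a connected analytic neighbourhood $U$ of $z$. This section vanishes at some point of $U\cap Z^\circ$. Since $Z$ is normal, $U\cap Z^\circ$ is connected, so the section vanishes on all of it. Its image in $\mathcal F^{\rm an}$ is therefore torsion, hence zero. By the factorisation in (1), $\alpha$ maps to zero in $\Gr^0_F$.
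\end{proof}

\begin{lem}\label{l-leray}
Let $g\colon A\to T$ be a morphism of reduced projective schemes, and let $A'\subset A$ and $T'\subset T$ be closed with $g(A')\subset T'$. Suppose that
$$
\HH^*(\{t\},\{t\}\cap T')\to\HH^*(A_t,A'_t)
$$
is bijective for each closed point $t\in T$. Then $\HH^*(T,T')\to\HH^*(A,A')$ is bijective.
\end{lem}
\begin{proof}
Let $j$ and $k$ be the inclusions of $A\setminus A'$ and $T\setminus T'$. Let $\mathcal C$ be the cone of $k_!\Q\to Rg_*j_!\Q$ in the derived category of mixed Hodge modules. By assumption, the cohomology of each stalk of $\mathcal C$ has $\Gr_F^p=0$ for $p\le0$. We need the same for $H^*(T,\mathcal C)$.

Stratify $T$ by smooth varieties on which the cohomology sheaves of $\mathcal C$ are admissible variations of mixed Hodge structure. By the excision and truncation sequences, it is enough to consider $H^*_c(U,\mathbb V)$, where $\mathbb V$ is such a variation on a stratum $U$ and $\Gr^p_F\mathbb V=0$ for $p\le 0$. This group and its Hodge filtration are computed by a filtered logarithmic de Rham complex on a compactification of $U$ \cite[3.11]{Sa}. The terms of $\Gr_F^p$ of that complex are locally free extensions of $\Omega^i_U\otimes\Gr_F^{p-i}\mathbb V$ with $i\ge0$. They vanish for $p\le0$.
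\end{proof}


\section{\bf Direct images of multiplier ideals}

The aim of this section is the following form of Theorem \ref{t-sheaf}.

\begin{thm}\label{t-sheaf-gen}
Let $(X,B+M)$ be a Calabi--Yau generalised pair, lc over the generic point of $Z$, such that $f\colon X\to Z$ is a contraction. Let $S$ be minimal among the strata of a dlt model which dominate $Z$, and let $r$ be its codimension. Then (1)--(4) of Theorem \ref{t-sheaf} hold for $\J_X$ and $\J_S=\J(S,B_S+M_S)$, with $\nu=\nu(\M)$.
\end{thm}

\subsection{The complex of a nef b-divisor}
Let $\M$ be a nef b-divisor. Choose a smooth model $p\colon W\to Z$ to which it descends with simple normal crossing support, and put
$$
\K(\M)=Rp_*\OO_W(K_W+\rdup{M_W}).
$$
Adding a principal divisor to $\M$ does not change this complex up to isomorphism.

On any birational model $Y$ put
$$
\Theta_Y=\rdup{M_Y}-M_Y,\qquad L_Y=K_Y+\rdup{M_Y}=K_Y+\Theta_Y+M_Y.
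$$
We call $Y$ a \emph{klt model of $\M$} if it is $\Q$-factorial and $(Y,\Theta_Y+M)$ is klt. Then $Y$ has klt singularities. An MMP on $L_Y$ takes klt models to klt models.

\begin{lem}\label{l-invariance}
The complex $\K(\M)$ does not depend on $W$. It is isomorphic to the derived direct image of $\OO_Y(L_Y)$, for any klt model $Y$. For a Calabi--Yau generalised pair $(X,B+M)$ it is isomorphic to $Rf_*\J_X$.
\end{lem}
\begin{proof}
Suppose that there is a morphism $\pi\colon W\to Y$. Then $K_W+M_W=\pi^*L_Y-D$, where $D$ has coefficients $<1$. So $K_W+\rdup{M_W}\ge\rddown{\pi^*L_Y}$, and the left hand side pushes down to $L_Y$. Thus $\pi_*\OO_W(K_W+\rdup{M_W})=\OO_Y(L_Y)$. The higher direct images vanish by \ref{ss-vanishing}(1). Every admissible $W$ is itself a klt model, so the first two claims follow by taking common resolutions. For the last one use $K_W+\rdup{M_W}=-\rddown{B_W}$ and \ref{ss-vanishing}(1) over $X$.
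\end{proof}

\begin{lem}\label{l-summand}
Let $h\colon W\bir V$ be a dominant map of models, of relative dimension $e$, and let $\M$ be a nef b-divisor on $V$. Then $\K(\M)[-e]$ is a direct summand of $\K(h^*\M)$.
\end{lem}
\begin{proof}
We can assume that $h$ is a morphism of smooth models, that $\M$ descends to $V$, and that $Q=-M_V$ and $h^*Q$ have simple normal crossing supports. By Grothendieck duality it is enough to find a left inverse of
$$
\OO_V(\rddown{Q})\to Rh_*\OO_W(\rddown{h^*Q}).
$$
Restricting to the intersection of $e$ general very ample divisors, we can assume $e=0$. Let $K_{W/V}$ be the ramification divisor. As $(V,Q-\rddown{Q})$ is klt, we have $\rddown{h^*Q}\le h^*\rddown{Q}+K_{W/V}$. Composing with this inclusion and the trace $Rh_*\omega_{W/V}\to\OO_V$ gives multiplication by $\deg h$ on $\OO_V(\rddown{Q})$.
\end{proof}

\subsection{Descent along Mori fibre spaces}
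The next lemma is the inductive step in the construction of the fibration of Theorem \ref{t-main}.

\begin{lem}\label{l-mfs}
Let $Y$ be a klt model of $\M$, and let $g\colon Y\to T$ be a Mori fibre space for $L_Y$ over $Z$, of relative dimension $d$. Suppose $\K(\M)\neq0$. Then there is a nef b-divisor $\M'$ on $T$ such that $T$ is a klt model of $\M'$ and
$$
\M\sim g^*\M',\qquad \K(\M)\simeq\K(\M')[-d].
$$
The general fibres of $g$ are rationally connected.
\end{lem}
\begin{proof}
\emph{Step 1.} We first construct $\M'$.
As $g$ is extremal, $T$ is $\Q$-factorial and every vertical prime divisor on $Y$ maps onto a divisor. The divisor $\rdup{M_Y}$ is pseudo-effective over $T$, hence nef over $T$. So $-K_Y=\rdup{M_Y}-L_Y$ is ample over $T$, and the general fibres are rationally connected \cite{Zh}.

The sheaves $\OO_Y(L_Y)$ and $\mathcal G=\OO_Y(-\rdup{M_Y})$ are Cohen--Macaulay \cite[Corollary 5.25]{KM}. So the Grothendieck dual of $\mathcal G$ is $\OO_Y(L_Y)[\dim Y]$. Since $-\rdup{M_Y}=K_Y-L_Y$, Kawamata--Viehweg vanishing gives $Rg_*\mathcal G=g_*\mathcal G$. This torsion-free sheaf is not zero, because $\K(\M)\ne0$.

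Thus, after adding a principal divisor to $\M$, the horizontal part of $M_Y$ is anti-effective. It is then zero, since $M_Y$ is pseudo-effective over $T$. Lemma \ref{l-nef}(2) gives $\M=g^*\M'$. Comparing coefficients, $M_Y=g^*M'_T$. Therefore
$$
Rg_*\mathcal G=\OO_T(-\rdup{M_T'}).
$$

\emph{Step 2.} Next we show that $T$ is a klt model of $\M'$.
Choose a general ample $\Q$-divisor $0\le H\sim_{\Q,T}-K_Y$ such that $(Y,H+\Theta_Y+M)$ is klt. Apply Theorem \ref{t-cbf}(1) to $(Y,H)$ over the base $T$, with nef part $-(K_Y+H)$. Let $C$ be the discriminant on $T$. If $E$ has multiplicity $m$ in $g^*P$, then $\mu_PC\ge1-1/m$. Since $m\rdup{x}-(m-1)\le\rdup{mx}$ for every real $x$, we get
$$
g^*(\rdup{M'_T}-C)\le\rdup{M_Y}.
$$
Let $w$ be a valuation of $T$, and choose $v$ over $w$ with $a(v,Y,H)$ minimal. The moduli b-divisor is nef, so $a(v,Y,H)\le a(w,T,0)-w(C)$. With $\Theta_T=\rdup{M'_T}-M_T'$, it follows that
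\begin{align*}
a(w,T,\Theta_T+M')&=a(w,T,0)-w(\rdup{M_T'})+w(\M')\\
&\ge a(v,Y,H)-v(\rdup{M_Y})+v(\M)\\
&=a(v,Y,H+\Theta_Y+M)>0.
\end{align*}

\emph{Step 3.} It remains to compare the complexes.
By Step 2, $T$ is klt, so $\OO_T(-\rdup{M'_T})$ is Cohen--Macaulay. Dualising the last formula of Step 1 gives
$$
Rg_*\OO_Y(L_Y)\simeq\OO_T(K_T+\rdup{M_T'})[-d].
$$
Now apply Lemma \ref{l-invariance}.
\end{proof}

\begin{lem}\label{l-fibration}
Let $(X,B+M)$ be a Calabi--Yau generalised pair such that $f\colon X\to Z$ is a contraction and $Rf_*\J_X\ne0$. Then there are a log resolution $W\to X$, a contraction $h\colon W\to V$ of some relative dimension $d\ge 0$ onto a smooth model, and a nef b-divisor $\M'$ descending to $V$, such that:
\begin{enumerate}
\item $\M\sim h^*\M'$ and $Rf_*\J_X\simeq\K(\M')[-d]$;
\item a general fibre $F$ of $h$ is rationally connected, $K_F+B_F\sim0$, and $\kappa(K_F+B_F^{>0})=0$;
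\item if the non-klt locus dominates $Z$, then $d\ge1$;
\item if the pair is lc over the generic point of $Z$, then each non-klt place which is horizontal over $Z$ is horizontal over $V$.
\end{enumerate}
\end{lem}
\begin{proof}
\emph{Step 1.} We begin with the construction of $h$.
Let $X_0$ be a dlt model, with $B_0=B_{X_0}$. Then $\Theta_{X_0}=B_0-\rddown{B_0}$ and $L_{X_0}=-\rddown{B_0}$. As $\Theta_{X_0}\le\Delta$ has coefficients $<1$, the variety $Y_0=X_0$ is a klt model of $\M$.

If $L_{Y_0}$ is not pseudo-effective over $Z$, run an MMP on it and apply Lemma \ref{l-mfs} to the resulting Mori fibre space. Repeat this on the base. We obtain
$$
X_0=Y_0\bir Y_0'\to Y_1\bir Y_1'\to\cdots\to Y_k=Y,
$$
where $Y$ is a klt model of a nef b-divisor $\M'$, and $L_Y=K_Y+\rdup{M'_Y}$ is pseudo-effective over $Z$. Let $h\colon W\to V$ be the induced morphism between high resolutions of $X_0$ and $Y$. Then (1) and (3) hold, and $F$ is rationally connected by \cite{GHS}.

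After changing the top form on $X$ we have
$$
K_W+B_W=-M_W=-h^*M'_V.
$$
In particular $K_F+B_F\sim0$. Since an MMP extracts no divisor, the construction also has the following property:
\begin{itemize}
\item[$(*)$] every prime divisor on $Y_i$ or $Y_i'$ is the image of a prime divisor on $X_0$.
\end{itemize}

\emph{Step 2.} Here we complete the proof of (2).
Let $\varphi$ be a rational function with no pole along those prime divisors of $X_0$ which are horizontal over $Y$. Suppose that $\varphi\in\C(Y_i)$ for some $i<k$. By $(*)$, $\varphi$ has no pole on the generic fibre of $Y_i'\to Y_{i+1}$, so $\varphi\in\C(Y_{i+1})$. By induction $\varphi\in\C(Y)$.

The negative part of $B_W$ is exceptional over $X_0$. So all multiples of the effective divisor $B_F^{>0}-B_F\sim K_F+B_F^{>0}$ have only constant sections.

\emph{Step 3.} From now on the pair is lc over the generic point of $Z$. We compare the discriminant with $\Theta_Y=\rdup{M_Y'}-M_Y'$.
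Let $a_Y$ and $\mathbf C$ be the function and the discriminant b-divisor attached to $(W,B_W+M_W)$ and $h$. Let $P\subset Y$ be a prime divisor and $\theta=\mu_P\Theta_Y$. By $(*)$ there is a prime divisor $E\subset X_0$ with $\ord_E|_Y=m\ord_P$ for a positive integer $m$. Put $b=\mu_EB_0\ge0$. Modulo integers,
$$
b\equiv-\mu_EM_{X_0}=-m\,\mu_PM'_Y\equiv m\theta.
$$
So $m(1-\theta)-(1-b)$ is an integer. It is larger than $-1$, hence non-negative. Thus
$$
1-\mu_PC_Y\le\frac{1-b}{m}\le1-\theta.
$$
This proves $C_Y\ge\Theta_Y$.

\emph{Step 4.} Finally we prove (4).
Consider $B_W+h^*M'_V=-K_W$ as the boundary of a usual sub-pair, without nef part. We can take it to be log smooth. Its discriminant b-divisor is $\mathbf C+\M'$. By Step 2, Theorem \ref{t-cbf}(2) applies. So there is a nef b-divisor $\NN$ with
$$
K_{V'}+C_{V'}+M'_{V'}+N_{V'}=0
$$
on every birational model $V'$ of $Y$. On $Y$ this reads
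$$
L_Y=-(C_Y-\Theta_Y)-N_Y.
$$
By Step 3 and Lemma \ref{l-nef}(1), over the generic point of $Z$ the b-divisor $\NN$ is the pullback of $-L_Y$. Hence
$$
a_Y(w)=a(w,Y,\Theta_Y+M')>0
$$
for every valuation $w$ of $Y$ which is horizontal over $Z$. So a non-klt place which is horizontal over $Z$ restricts trivially to $\C(Y)$.
\end{proof}

\subsection{The klt case}
We now treat the pairs that occur on the minimal stratum.

\begin{lem}\label{l-torsion-free}
Let $(Y,B+M)$ be a Calabi--Yau generalised pair which is klt over the generic point of $Z$, and suppose that $Z$ is affine. Then the cohomology sheaves of $\K(\M)$ are torsion-free, and $\K(\M)$ is the direct sum of its shifted cohomology sheaves.
\end{lem}
\begin{proof}
We use induction on $\dim Y$. By Stein factorisation we can assume that $f\colon Y\to Z$ is a contraction. Choose $0\ne s\in\OO(Z)$ such that the pair is klt over $Z^\circ=\{s\neq0\}$. Let $Y^\circ$ be a small $\Q$-factorialisation of $f^{-1}(Z^\circ)$.

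\emph{Step 1.} First suppose that $K_{Y^\circ}$ is pseudo-effective over $Z^\circ$.
By Lemma \ref{l-nef}(1), on the generic fibre we have $B=0$ and $K_{Y^\circ}=-M_{Y^\circ}\equiv0$. So $M_{Y^\circ}\sim_\Q0$ there \cite[V, Corollary 4.9]{Na}. By Lemma \ref{l-nef}(2), $\M$ is $\Q$-linearly equivalent to the pullback of a divisor $N$, nef over $Z$, on a resolution $Z'\to Z$.

As $Z$ is affine, there is a divisor $E\ge0$ on $Z'$ with $-E$ ample. Choose a resolution $W$ of $Y$ with a morphism $h\colon W\to Z'$, such that $\Supp M_W\cup\Supp h^*E$ is simple normal crossing. For small $\epsilon>0$ and general $0\le H\sim_\R N-\epsilon E$, put
$$
\Gamma=\Theta_W+\epsilon h^*E+h^*H.
$$
Then $(W,\Gamma)$ is log smooth and klt, and $K_W+\rdup{M_W}\sim_\R K_W+\Gamma$. We conclude by \ref{ss-vanishing}(2).

\emph{Step 2.} In the remaining case we replace $Y$ with a convenient model.
An MMP on $K_{Y^\circ}$ over $Z^\circ$ ends with a Mori fibre space $Y_1^\circ\to T^\circ$. Extend it to a contraction $g\colon Y_1\to T$ of models over $Z$, in such a way that $-K_{Y_1^\circ}$ extends to a $g$-ample $\Q$-divisor $A$. Subtracting a large integer multiple of $\Div(s)$ from $\M$ changes neither $\K(\M)$ nor the pair over $Z^\circ$, and it makes $-(K_{Y_1}+M_{Y_1})$ effective. So we can assume $Y=Y_1$.

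Theorem \ref{t-cbf}(1) gives a Calabi--Yau generalised pair on $T$ with log discrepancies $a_T$. It is klt over $Z^\circ$. Valuations horizontal over $T$ have positive log discrepancy. So the valuative description of multiplier ideals in \ref{ss-gpairs}(1) gives $g_*\J_Y=\J_T$. By Lemma \ref{l-invariance} and induction, it is now enough to show that $R^ig_*\J_Y=0$ for $i>0$.

\emph{Step 3.} We prove this vanishing by perturbing $\M$.
Take a resolution $\pi\colon W\to Y$ to which $\M$ descends, such that the supports of $M_W$, $\pi^*A$ and $\Div(s)$ have simple normal crossing union. After subtracting a multiple of $\Div(s)$ from $A$, we have $\pi^*A\le M_W$ along every prime divisor over $\{s=0\}$. For small $\epsilon>0$ put
$$
M_\epsilon=(1-\epsilon)M_W+\epsilon\pi^*A.
$$
Then $\rdup{M_\epsilon}=\rdup{M_W}$ along those prime divisors. Over $Z^\circ$,
$$
K_W+M_\epsilon=-(1-\epsilon)B_W+\epsilon(K_W-\pi^*K_Y).
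$$
Both $Y$ and $(Y,B+M)$ are klt over $Z^\circ$. So over $Z^\circ$ the divisor $K_W+\rdup{M_\epsilon}$ is effective and $\pi$-exceptional, as is $K_W+\rdup{M_W}$. Therefore
$$
\pi_*\OO_W(K_W+\rdup{M_\epsilon})=\pi_*\OO_W(K_W+\rdup{M_W})=\J_Y.
$$
Now $M_\epsilon$ is nef and big over $Y$ and over $T$, so \ref{ss-vanishing}(1) gives the required vanishing.
\end{proof}

The next bound is of the classical Bochner type. It is closely related to the structure theorems for klt Calabi--Yau generalised pairs in \cite{MWWZ}. We give a direct proof.

\begin{lem}\label{l-klt-bound}
Let $(Y,B+M)$ be a klt Calabi--Yau generalised pair over a point. Put $c=\dim Y$ and $\nu=\nu(\M)$. Then
$$
h^j(Y,\OO_Y)\le\binom{c-\nu}{j}.
$$
If equality holds for some $0<j<c-\nu$, then $Y$ has a rational map with rationally connected general fibres onto a finite quotient of an abelian variety of dimension $c-\nu$.
\end{lem}
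\begin{proof}
\emph{Step 1.} We construct a dominant map $Y\bir R$ with rationally connected general fibres, such that $R$ is terminal, $K_R\sim_\Q0$, and
$$
a(v,Y,B+M)\ge a(v|_R,R,0)
$$
whenever $v|_R$ is not trivial.

Take a small $\Q$-factorialisation of $Y$, and then a $\Q$-factorial terminalisation $Y'$ of that klt variety \cite[Corollary 1.4.3]{BCHM}. The divisor $B_{Y'}$ is effective. If $K_{Y'}$ is pseudo-effective, then $R=Y'$ works, by Lemma \ref{l-nef}(1) and \cite[V, Corollary 4.9]{Na}. Otherwise an MMP on $K_{Y'}$ ends with a Mori fibre space. Its base carries a klt Calabi--Yau generalised pair by Theorem \ref{t-cbf}(1). We conclude by induction on dimension and \cite{Zh}\cite{GHS}.

Put $m=\dim R$. Both $Y$ and $R$ have rational singularities, and the general fibres are rationally connected. So $h^j(Y,\OO_Y)$ is the dimension of the space of holomorphic $j$-forms on a resolution of $R$.

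\emph{Step 2.} We show that this dimension is at most $\binom mj$.
We can assume $m>0$. Since $R$ is not uniruled, $\Omega_R$ is nef on a general complete intersection curve of high degree \cite{Mi}. It has degree zero there. So no subsheaf of $\Omega^j$ on the smooth locus of $R$ has positive degree.

Let $\omega_1,\dots,\omega_l$ be a maximal set of holomorphic $j$-forms independent over $\C(R)$, so that $l\le\binom mj$. The saturation of the subsheaf they generate has non-positive degree. Hence their exterior product in $\bigwedge^l\Omega^j$ has no zero in codimension one. By Cramer's rule, any other holomorphic $j$-form is a combination of the $\omega_i$ with coefficients regular in codimension one. These coefficients are constant.

\emph{Step 3.} We show that $m\le c-\nu$.
Let $\tilde R\to R$ be the index one cover, so that $K_{\tilde R}\sim 0$. Let $\tilde Y$ be the normalisation of $Y$ in a compositum of $\C(Y)$ and $\C(\tilde R)$. Suppose that a prime divisor $E\subset Y$ restricts to a multiple of $\ord_P$ on $R$. Step 1 gives $a(\ord_P,R,0)\le1$. As $R$ is terminal, $P$ is a divisor on $R$, and $\tilde R\to R$ is unramified over it. It follows that $\tilde Y\to Y$ is \'etale in codimension one. Hence the pair pulls back to a klt Calabi--Yau generalised pair on $\tilde Y$, with the same $\nu$.

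The volume form of $\tilde R$ gives a non-zero holomorphic $m$-form on a resolution of $\tilde Y$. So $H^m(\tilde Y,\OO_{\tilde Y})\ne0$. But $\OO_{\tilde Y}=\J_{\tilde Y}$. By Lemma \ref{l-invariance} and \ref{ss-vanishing}(1), its cohomology vanishes in degrees above $c-\nu$. This proves the bound.

\emph{Step 4.} Suppose that equality holds with $0<j<c-\nu$.
Then $m=c-\nu$, and by Step 2 the bundle $\Omega^j$ is trivial on the smooth locus of $R$. A general complete intersection surface lies in this locus, and on it
$$
0={\rm ch}_2(\Omega^j)=-\binom{m-2}{j-1}c_2(\Omega).
$$
A klt projective variety which is smooth in codimension two, has $K\equiv0$, and has $c_2=0$ on such a surface is a finite quotient of an abelian variety \cite[Theorem 1.17]{GKP}. This applies to $R$.
\end{proof}

\subsection{Proofs of Theorem \ref{t-sheaf} and Corollary \ref{c-scheme}}

\begin{proof}(of Theorem \ref{t-sheaf-gen})
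We can assume $Rf_*\J_X\ne0$. Take $h\colon W\to V$, $d$ and $\M'$ as in Lemma \ref{l-fibration}. We can assume that $W$ dominates the given dlt model $X_0$, and that $K_W+B_W=-h^*M'_V$.

Choose a chain of strata $X_0=S_0\supset S_1\supset\dots\supset S_r=S$, each a divisor in the previous one. None is contained in the non-lc locus, which is vertical over $Z$. Put $S_0'=W$, and let $S'_{i+1}\subset S'_i$ be the birational transform of $S_{i+1}$. Then $S'=S'_r$ is a component of the intersection of $r$ components $D_1,\dots,D_r$ of $B_W$ of coefficient one. By Lemma \ref{l-fibration}(4), $S'$ dominates $V$.

Put $B_{S'}=(B_W-\sum D_i)|_{S'}$. Adjunction gives
$$
K_{S'}+B_{S'}\sim-(h|_{S'})^*M_V',
$$
and $B_{S'}$ pushes down to $B_S$. So $(S,B_S+M_S)$ is a Calabi--Yau generalised pair whose nef part is the pullback of $\M'$. It is klt over the generic point of $Z$, by minimality of $S$.

(1) The map $S'\to V$ has relative dimension $d-r$. By Lemmas \ref{l-invariance} and \ref{l-summand}, $\K(\M')[r-d]$ is a direct summand of $Rf_{S*}\J_S$. Now use $Rf_*\J_X\simeq\K(\M')[-d]$.

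(2) and (3). Torsion-freeness follows from (1) and Lemma \ref{l-torsion-free}. Let $t\in Z$ be general and let $\Sigma$ be a component of $S_t$. It carries a klt Calabi--Yau generalised pair of dimension $n-r$, and it dominates the irreducible variety $V_t$. Its nef part has numerical dimension $\nu$, because it and $\M|_{W_t}$ are both pulled back from $\M'|_{V_t}$. Lemma \ref{l-summand}, applied to $\Sigma\bir V_t$ over a point, gives
$$
\rank R^qf_*\J_X=h^{q-d}(V_t,K_{V_t}+\rdup{M_V'|_{V_t}})\le h^{q-r}(\Sigma,\OO_\Sigma).
$$
Both claims now follow from Lemma \ref{l-klt-bound}.

(4) Here the pair on $S$ is klt, so $\J_S=\OO_S$ and $S$ has rational singularities. We can assume that $Z$ is affine. Put $\mathcal F_j=R^jf_{S*}\OO_S$. By Lemma \ref{l-torsion-free} and duality,
$$
Rf_{S*}\omega_S[\dim S]\simeq\bigoplus_j R\mathcal Hom(\mathcal F_j,\omega_Z^\bullet)[j].
$$
The left hand side has torsion-free cohomology by \ref{ss-vanishing}(2). For $i\ne-\dim Z$ the sheaf $\mathcal Ext^i(\mathcal F_j,\omega_Z^\bullet)$ is torsion, so it vanishes. Thus $\mathcal F_j$ is zero or maximal Cohen--Macaulay, and so are its direct summands. Now apply (1).
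\end{proof}

\begin{proof}(of Theorem \ref{t-sheaf})
Apply Theorem \ref{t-sheaf-gen} to the Calabi--Yau generalised pair given by \ref{ss-gpairs}(2).
\end{proof}

\begin{proof}(of Corollary \ref{c-scheme})
The cokernel embeds in $R^1f_*\J(X,B)$. If the non-klt locus does not dominate $Z$, then the cokernel is torsion, hence zero by Theorem \ref{t-sheaf}(2). Otherwise, a non-zero cokernel forces $d=1$ in Lemma \ref{l-fibration}. Then $F=\PP^1$ and $B_F$ is integral of degree two. It is effective, because $\kappa(K_F+B_F^{>0})=0$.
\end{proof}

\begin{exa}\label{e-non-lc}
Let $\mathcal L$ be a line bundle on a smooth variety $T$, and let $p\colon X=\PP(\OO_T\oplus\mathcal L)\to T$. Let $D$ be a section with normal bundle $\mathcal L^{-1}$, and put $B=2D$. Then
$$
\OO_X(K_X+B)\simeq p^*(\omega_T\otimes\mathcal L^{-1}),\qquad Rp_*\J(X,B)\simeq\mathcal L[-1].
$$

First let $T$ be a projective curve of genus $g$, let $\mathcal L=\omega_T$, and let $Z$ be a point. Then $K_X+B\sim0$ and $h^1(X,\J(X,B))=g$ is unbounded.

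Next let $T=E\times E^\vee\to Z=E^\vee$ for an elliptic curve $E$, and let $\mathcal L$ be the Poincar\'e bundle. Then $K_X+B\equiv_Z0$, and $R^2f_*\J(X,B)$ is a non-zero sheaf supported at one point.
\end{exa}


\section{\bf Non-klt loci in all degrees}

We turn to the fibres. The generalised form of Theorem \ref{t-main} is as follows.

\begin{thm}\label{t-main-gen}
Let $(X,B+M)$ be a Calabi--Yau generalised pair with non-klt locus $N$, such that $f\colon X\to Z$ is a contraction. Let $z\in Z$ be a closed point. Then (1) and (2) of Theorem \ref{t-main} hold with $\nu=\nu(\M)$ and with $B_W$ as in \ref{ss-gpairs}(1). In (2) we also have $M_W|_F\sim0$.
\end{thm}

\begin{lem}\label{l-big}
Let $(X,B+M)$ be a generalised pair with non-klt locus $N$. Let $g\colon X\to T$ be a contraction of models with $-(K_X+B+M)$ nef and big over $T$. Then for each closed point $z\in Z$,
$$
\HH^*(X_z,N_z)\simeq\HH^*(T_z,g(N)_z).
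$$
\end{lem}
\begin{proof}
By \ref{ss-vanishing}(1), $R^qg_*\J_X=0$ for $q>0$. By Lemma \ref{l-compare}(1), $\HH^q(X_t,N_t)=0$ for all $q>0$ and all closed points $t\in T$. As $X_t$ is connected, $\HH^0(X_t,N_t)$ is zero for $t\in g(N)$ and is $\C$ otherwise. So Lemma \ref{l-leray} applies to $X_z\to T_z$.
\end{proof}

In particular, $\HH^*(X_z,N_z)$ is unchanged by a crepant birational morphism between generalised pairs. For Calabi--Yau generalised pairs it is therefore unchanged by divisorial contractions and flips.

The next lemma handles the cases not covered by Theorem \ref{t-sheaf-gen}. Its Step 3 is the stabilisation argument of \cite[proof of Lemma 3.4, Steps 5--7]{Bir}.

\begin{lem}\label{l-non-lc}
In the setting of Theorem \ref{t-main-gen}, suppose that $X_z$ meets either the non-lc locus or a non-klt centre which does not dominate $Z$. Then $\HH^q(X_z,N_z)=0$ for all $q$.
\end{lem}
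\begin{proof}
\emph{Step 1.} We reduce to a non-lc pair on a dlt model.
We can assume that $Z$ is affine. In the second case choose $0\neq s\in\OO(Z)$ vanishing on the image of the centre. Add $\epsilon\Div(s)$ to $B$ and subtract it from $\M$. For small $\epsilon>0$ this does not change $N$, and the centre now lies in the non-lc locus. So we can assume that $X_z$ meets the non-lc locus.

By Lemma \ref{l-big} we can pass to a dlt model. Thus $B=\Delta+G$, $N=\rddown{\Delta}$, and $\Supp G$ meets $X_z$.

\emph{Step 2.} We run an MMP on $K_X+\Delta+M=-G$ over $Z$, with scaling of an ample divisor $A$.
Denote its models by $X_i$ and its scaling numbers by $\lambda_i$. Each $(X_i,\Delta_i+M)$ is dlt. So $(X_i,B_i+M)$ has non-klt locus $N_i=\rddown{\Delta_i}$ and non-lc locus $\Supp G_i$. The log discrepancies of $(X_i,B_i+M)$ do not depend on $i$, so $\Supp G_i$ meets $X_{i,z}$. The groups $\HH^*(X_{i,z},N_{i,z})$ do not depend on $i$ either.

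Suppose that the MMP ends with a Mori fibre space $g\colon X_i\to T$. Then $G_i$ is ample over $T$, so $g(N_i)=T$. Lemma \ref{l-big}, applied to $(X_i,\Delta_i+M)$, gives
$$
\HH^*(X_{i,z},N_{i,z})\simeq\HH^*(T_z,T_z)=0.
$$

\emph{Step 3.} In the other cases we show that $X_{i,z}\subset\Supp G_i$ for some $i$, which proves the lemma.
We have $\lambda_i\to0$; if the MMP terminates, we repeat the last model with $\lambda_i=0$. The divisor $G_i$ is positive on each contracted ray. So $\Supp G_{i+1}$ contains the flipped locus, or the image of the contracted divisor. Hence $X_{i+1}\setminus\Supp G_{i+1}$ is an open subset of $X_i\setminus\Supp G_i$. Put $U_i=X_{i,z}\setminus\Supp G_i$. The number of irreducible components of $U_i$ cannot increase. So there is $k$ such that $U_i$ is dense in $U_k$ for all $i\ge k$.

Suppose $U_k\neq\emptyset$. As $X_{k,z}$ is connected, the closure of some component of $U_k$ meets $\Supp G_k$. Join a very general point of this component to a point of $\Supp G_k$ by an irreducible curve $C\subset X_{k,z}$. Then $G_k\cdot C>0$.

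On the other hand, for $i\ge k$ the map $X_k\bir X_i$ is an isomorphism at the generic point of $C$. Its steps are non-positive for $-G_k+\lambda_iA_k$, and the pushdown of this divisor to $X_i$ is nef over $Z$. Comparing pullbacks on a common resolution gives
$$
(-G_k+\lambda_iA_k)\cdot C\ge0.
$$
In the limit $G_k\cdot C\le0$, a contradiction.
\end{proof}

\begin{proof}(of Theorem \ref{t-main-gen})
There is nothing to prove unless $\HH^q(X_z,N_z)\ne0$. By Lemma \ref{l-non-lc} we can then shrink $Z$ around $z$ so that the pair is lc and all its non-klt centres dominate $Z$. Every stratum of the dlt model now surjects onto $Z$. So $r$ is the largest codimension of a stratum.

Apply Theorem \ref{t-sheaf-gen} to a stratum of codimension $r$. The sheaf $R^qf_*\J_X$ is torsion-free, and Lemma \ref{l-compare}(2) gives
$$
\dim\HH^q(X_z,N_z)\le\rank R^qf_*\J_X\le\binom{n-r-\nu}{q-r}.
$$
This is (1).

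In particular $R^qf_*\J_X\neq0$, so Lemma \ref{l-fibration} provides $h\colon W\to V$. The complex $\K(\M')[-d]$ has no cohomology in degrees below $d$, so $d\le q$. The subvariety $S'\subset W$ in the proof of Theorem \ref{t-sheaf-gen} has codimension $r$ and dominates $V$, so $r\le d$. The other claims of (2) are contained in Lemma \ref{l-fibration}.
\end{proof}

\begin{proof}(of Theorem \ref{t-main})
Combine Theorem \ref{t-main-gen} with \ref{ss-gpairs}(2).
\end{proof}

\begin{proof}(of Corollary \ref{c-lefschetz})
We use the exact sequence
$$
\HH^q(X_z,N_z)\to\HH^q(X_z)\to\HH^q(N_z)\to\HH^{q+1}(X_z,N_z).
$$
By Theorem \ref{t-main}(1), the relative groups vanish in degrees below $r$, and have dimension at most one in degree $r$. In cases (1) and (2) they all vanish, by Lemma \ref{l-non-lc}.

In case (3) suppose that one of them is not zero. Take $W\to V$ as in Theorem \ref{t-main}(2), with $E$ a divisor on $W$. Then $\phi^*(K_X+B)$ is trivial on $F$, while $E|_F$ is effective and non-zero. So $-\phi^*(K_X+B)-tE$ is not pseudo-effective over $Z$ for any $t>0$, contrary to the assumption.
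\end{proof}

\begin{rem}\label{r-degree-one}
We explain how \cite[Theorem 1.2]{Bir} follows. By \cite[2.14]{Bir} one can assume that $z$ is closed. After an \'etale base change, the $k\ge2$ connected components of $N_z$ lie in distinct connected components of the non-klt locus. We have $r\ge1$ and
$$
k-1\le\dim\HH^1(X_z,N_z)\le\binom{n-r-\nu}{1-r}.
$$
So $r=1$ and $k=2$. By Theorem \ref{t-main}(2), the pair is lc over $z$ and $F=\PP^1$. The conditions on $B_F$ say that it is the sum of two distinct points. All non-klt places are horizontal over $V$, so they are the divisors through these two points. Their images on $X$ dominate $Z$ and are the two connected components of the non-klt locus.
\end{rem}


\end{document}
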